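\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator*{\Av}{Av}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Delocalization of Plasmon Resonances in Random Arrays of Nanoparticles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the plasmon resonances of an infinite array of nanoparticles with
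random shapes, coupled through their dipole fields, in dimension $d\geq 2$.
We prove that, almost surely and however strong the disorder, no resonant mode
has a finite moment of any positive order. Hence Anderson localization, whether
exponential, polynomial or dynamical, does not occur at any frequency. We then
show that the energy deposited by a point source spreads, as the loss $\eta$
tends to zero, with an exponent at least that of the length $\eta^{-1/d}$.
These results give a rigorous form to the delocalization predicted by Levitov
for dipolar interactions. The main step is a lower bound on the coupling
between distant particles, which we obtain from homogenization at positive loss
and subharmonicity in the frequency.
\end{abstract}

\noindent{\footnotesize{\bf Mathematics subject classification (MSC2020):}
47B80, 82B44, 78A48, 35B27}

\section{Introduction}

A metallic nanoparticle resonates when its permittivity contrast meets an
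eigenvalue of its Neumann--Poincar\'e operator. Ammari, Deng and Millien
\cite{ADM} derived this picture from Maxwell's equations. They showed that a
small particle radiates like a dipole given by its polarization tensor, and
they computed how the resonances of two particles move as the particles
approach each other. The samples used in sensing, imaging and photothermal
therapy contain a great many particles, no two of which are alike. For such a
sample, the basic question is whether disorder confines each resonant mode to a
few particles. The answer determines how far from a source the absorbed energy
is deposited when the metal has small loss.

The physics literature offers conflicting answers. Anderson localization of
plasmons was put forward in \cite{SSS} as the origin of hot spots, and a
localization transition was observed numerically in \cite{MCG}. Stockman,
Faleev and Bergman \cite{SFB} argued that strongly localized plasmons exist but
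must be dark. The difficulty is that a dipole field decays like $|x|^{-d}$,
which is the borderline case left out of Anderson's original argument
\cite{And}. For faster decay, and so for a chain or a planar layer of particles
in space, strong disorder is known to produce power-law localized
eigenfunctions \cite{AM,Shi}. At the borderline, Levitov \cite{Lev1,Lev2}
observed that the expected number of resonant partners of a site diverges
logarithmically, and he predicted delocalization at every strength of the
disorder. This count uses the bare interaction, which the intervening sites
could screen. For some long-range kernels they are indeed believed to do so,
and localization survives \cite{DKSS}. Aizenman and Warzel \cite{AW1,AW2} made
resonance counting rigorous, but their criterion takes a lower bound on the
Green function as an input. To our knowledge, neither such a bound nor any
form of delocalization has been proved for the dipolar model.

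In this paper we prove that the dipole interaction cannot be screened, and we
deduce delocalization. We work with the coupled dipole operator $H$ of an array
whose resonant frequencies are independent random variables. Our first result
is that, almost surely, every eigenfunction $\psi$ of $H$ satisfies
\[
\sum_{x\in\Z^d}|x|^{\epsilon}|\psi(x)|^2=\infty\qquad\text{for all }\epsilon>0 .
\]
This covers dark modes as well as bright ones, and it requires no condition on
the frequency or on the strength of the disorder. Our second result is that the
upper transport exponent of every order is at least $1/d$, the value suggested
by Levitov's count. Levitov's prediction in its strongest form is that $H$ has
no eigenvalue at all. We fall short of this: square summable modes whose tails
carry no positive moment are not excluded.

The proof runs as follows. At positive loss, homogenization shows that the
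Green function typically decays at least like $|x|^{-d+o(1)}$. Jensen's
inequality at infinite frequency shows that it cannot decay faster. If
localized modes existed, resonance counting would force a strictly faster decay
on a set of real frequencies of positive measure, and subharmonicity would
carry that decay to nearby complex frequencies. The ingredients have known
origins. The corrector is that of \cite{PV}, and the iteration over scales is
modelled on \cite{AL,GNO}. The use of subharmonicity for lower bounds goes back
to \cite{Her,SS}. Passing from eigenfunctions to a set of energies is the idea
of \cite{SW}, and tuning one site to resonance is that of \cite{AW1}. The
principle that slow transport forces localization is due to \cite{GK}, and was
used to prove dynamical delocalization in \cite{GKS}.

We introduce the operator $H$ in section \ref{sec:model}, and in section
\ref{sec:drude} we relate its resolvent to the absorbed energy. Section
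\ref{sec:resolvent} determines the decay of the Green function at positive
loss. Section \ref{sec:main} treats real frequencies and leads to the two main
results, Theorems \ref{thm:eig} and \ref{thm:transport}. Some comments follow
in section \ref{sec:end}, and an appendix collects the properties of the dipole
kernel.

\section{Plasmonic resonances of a random array}\label{sec:model}

Let $D\subset\R^d$, $d\geq2$, be a particle of permittivity $\varepsilon_c$ in
a medium of permittivity $\varepsilon_m$, and put
$\lambda=(\varepsilon_c+\varepsilon_m)/(2(\varepsilon_c-\varepsilon_m))$. A
uniform field $F$ induces the dipole moment $M(\lambda,D)F$, where $M$ is the
polarization tensor \cite{ADM}. If $D$ is an ellipsoid and $n$ is one of its
axes, then
\[
M(\lambda,D)\,n=\frac{|D|}{\lambda-\frac12+V}\;n ,
\]
where $V\in(0,1)$ is the depolarization factor of that axis. For an elongated
particle the resonance along the long axis is well separated from the others,
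and $V$ is set by the aspect ratio.

We place a particle $D_x$ at each point $x\in\Z^d$, retain this one resonance,
and let the particles interact as point dipoles. A dipole $P$ at the origin
creates the field $-\omega_d^{-1}\sT(x)P$, where $\omega_d$ is the area of the
unit sphere and
\begin{equation}\label{eq:T}
\sT(x)=\frac{1}{|x|^d}\Big(I-d\,\frac{xx^{T}}{|x|^2}\Big)\quad (x\neq0),
\qquad \sT(0)=0 .
\end{equation}
Write the moment of $D_x$ as $|D_x|^{1/2}\psi(x)n_x$, and put
$a_x=(|D_x|/\omega_d)^{1/2}n_x$. A source-free oscillation is then a solution
of $H\psi=(\frac12-\lambda)\psi$, where
\begin{equation}\label{eq:H}
(H\psi)(x)=V_x\psi(x)+\sum_{y\in\Z^d}a_x\cdot\sT(x-y)a_y\,\psi(y).
\end{equation}
This derivation serves as motivation only. All our statements concern the
operator \eqref{eq:H} on $\ell^2(\Z^d)$, under the following assumptions.
\begin{itemize}
\item The random variables $V_x\in\R$ and $a_x\in\R^d$, $x\in\Z^d$, are all
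independent.
\item The $V_x$ have a common law $\rho$, which is absolutely continuous and
compactly supported.
\item The $a_x$ have a common law, are bounded, and are almost surely nonzero.
\end{itemize}
The $a_x$ may be deterministic, which is the case of aligned particles. They
may also be arbitrarily small, which is the case of a dilute array, or
equivalently of strong disorder.

We write $\phi(x)=\int e^{ik\cdot x}\hat\phi(k)\,dk$, where $dk$ is the
normalized measure on the torus $[-\pi,\pi]^d$. We let $\sT$ also denote the
convolution with \eqref{eq:T}. For $L\geq2$ we put
$S_L=\{y\in\Z^d: L\leq|y|<2L\}$, and $\Av_{y\in S_L}$ is the arithmetic mean
over this set. The next lemma is proved in Appendix \ref{app}.

\begin{lemm}\label{lem:kernel}
{\rm (i)} The symbol $\st$ of $\sT$ is Hermitian, smooth on the torus away from
$k=0$, and satisfies
\begin{equation}\label{eq:mikhlin}
|\partial^\alpha \st(k)|\leq C_\alpha|k|^{-|\alpha|}\qquad\text{for all }\alpha.
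\end{equation}
{\rm (ii)} Any symbol with the bounds \eqref{eq:mikhlin} has a convolution
kernel that is $O(|x|^{-d})$.

\noindent{\rm (iii)} The matrix entries of $H$ satisfy
\[
\lim_{c\to0}\ \limsup_{L\to\infty}\ \Av_{y\in S_L}
\Pb\big(|H(y,0)|<cL^{-d}\big)=0 .
\]
\end{lemm}

Thus $H=V+\sA^*\sT\sA$, with $(\sA\psi)(x)=a_x\psi(x)$, is real, self-adjoint
and bounded. We fix a constant $b$ such that $\|H\|\leq b$ for all admissible
values of the random variables.

\section{Drude's model and the absorbed energy}\label{sec:drude}

For a Drude metal in vacuum, with plasma frequency $\omega_p$ and relaxation
time $\tau$, the spectral parameter is
\[
z=\frac12-\lambda=\frac{\omega(\omega+i\tau^{-1})}{\omega_p^2}.
\]
We write $z=E+i\eta$, so that $E$ is the squared frequency in units of
$\omega_p^2$ and $\eta>0$ measures the loss. Let
\[
G(z)=(H-z)^{-1},\qquad G(x,y;z)=(G(z)\delta_y)(x)=G(y,x;z).
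\]
When the particle at the origin is driven, the particle at $x$ absorbs a power
proportional to $\eta|G(x,0;z)|^2$. After integration over the frequency, the
$p$-th moment of the absorbed energy is
\begin{equation}\label{eq:Ip}
\mathcal I_p(\eta)=\frac{\eta}{\pi}\,\Ex\int_\R\sum_{x}|x|^p\,
|G(x,0;E+i\eta)|^2\,dE .
\end{equation}
By Plancherel's theorem,
\begin{equation}\label{eq:abel}
\mathcal I_p(\eta)=2\eta\int_0^\infty e^{-2\eta t}\,m_p(t)\,dt,\qquad
m_p(t)=\Ex\sum_x|x|^p\,|(e^{-itH}\delta_0)(x)|^2 .
\end{equation}
So $\mathcal I_p$ is also the usual time-averaged moment of a wave packet. It
is a moment of a probability measure, and therefore $\mathcal I_p^{1/p}$ is
nondecreasing in $p$. The informative values of $p$ are the small ones, since
large moments already feel the tail of the bare interaction.

\section{Resolvent estimates}\label{sec:resolvent}

In the first three parts of this section, $z=E+i\eta$ is fixed with $\eta>0$,
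and $G=G(z)$. Constants may depend on $z$.

\subsection{Definitions}

Let $W\subset\mathbb C^d$ be the complex span of the support of the law of
$a_0$. Replacing $\sT$ by its compression to $W$ changes neither $H$ nor the
bounds \eqref{eq:mikhlin}. We do so, and all vector fields below take their
values in $W$.

Let $\Omega$ be the underlying product probability space. The lattice shifts
act on $L^2(\Omega)$ by unitary operators $U_x=\int e^{ip\cdot x}\,d\Pi(p)$.
For a random variable $f$ we write $f_x=U_xf$. With the convention $\st(0)=0$,
we define the bounded self-adjoint operators
\[
\mathcal T_k=\int\st(k+p)\,d\Pi(p)\qquad\text{on }L^2(\Omega;W).
\]
The corrector is the square integrable random linear form $\xi$ on $W$ given by
\begin{equation}\label{eq:xi}
\xi e=\big(V_0+a_0^T\mathcal T_0\,a_0-z\big)^{-1}(a_0\cdot e),\qquad e\in W,
\end{equation}
and the effective polarization tensor is $\sm=\Ex[a_0\xi]$.

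The imaginary part of $\bar e\cdot\sm e$ equals $\eta\,\Ex|\xi e|^2$, which is
positive for $e\neq0$. Hence $\sm$ is invertible and $\im\sm^{-1}$ is negative
definite. Since $\st$ is Hermitian, the matrix $I+\st\sm=(\sm^{-1}+\st)\sm$ has
a uniformly bounded inverse, and this inverse satisfies \eqref{eq:mikhlin}.
By Lemma \ref{lem:kernel}, the convolution operator
\begin{equation}\label{eq:R}
\sR=(I+\sT\sm)^{-1}\quad\text{is bounded, and}\quad|\sR(x)|\leq C|x|^{-d}.
\end{equation}
We denote by $\one_{\leq r}$ and $\one_{>r}$ the multiplication by the
indicator functions of $\{|x|\leq r\}$ and $\{|x|>r\}$.

\subsection{Response to slowly varying fields}

\begin{lemm}\label{lem:twoscale}
There is a bounded function $\gamma\geq0$ with $\gamma(k)\to0$ as $k\to0$ such
that, for every deterministic $F\in\ell^2(\Z^d;W)$,
\[
\Ex\sum_x\big|(G\sA^*F)(x)-\xi_x(\sR F)(x)\big|^2\leq\int\gamma(k)|\hat F(k)|^2\,dk .
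\]
\end{lemm}

\begin{proof}
Put $\phi=\sR F$, $u(x)=\xi_x\phi(x)$ and $\zeta=a_0\xi-\sm$. Then $u\in\ell^2$
almost surely, and $\sA u=\sm\phi+\zeta\phi$. The operator $\mathcal T_0$
annihilates constants, so \eqref{eq:xi} reads
$(V_x-z)\xi_x+a_x^T(\mathcal T_0\zeta)_x=a_x^T$. Therefore
\[
(H-z)u=\sA^*(\phi+\sT\sm\phi)+\sA^*w=\sA^*F+\sA^*w,\qquad
w=\sT(\zeta\phi)-(\mathcal T_0\zeta)\phi .
\]
We have
\[
w(x)=U_x\int e^{ik\cdot x}\,(\mathcal T_k\zeta-\mathcal T_0\zeta)\,\hat\phi(k)\,dk .
\]
Indeed, the corresponding formula for $\sT(\zeta\phi)$ is a direct computation
when the kernel is finitely supported, and follows in general by taking Fej\'er
means. Since $U_x$ is unitary, Parseval's identity gives
\[
\Ex\|w\|^2\leq C\int\Big(\int|\st(k+p)-\st(p)|^2\,d\nu(p)\Big)|\hat\phi(k)|^2\,dk,
\]
where $\nu$ is the sum of the spectral measures of the entries of $\zeta$. The
shifts are ergodic and $\Ex\zeta=0$, so $\nu(\{0\})=0$. As $\st$ is bounded and
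continuous away from $0$, the inner integral is bounded and tends to zero as
$k\to0$. We conclude from $\|G\|\leq1/\eta$ and $|\hat\phi|\leq C|\hat F|$.
\end{proof}

Lemma \ref{lem:twoscale} applies only to smooth sources. The next lemma applies
to all sources, because an arbitrary source reaches distant sites only through
a commutator that is nearly compact.

\begin{lemm}\label{lem:offdiag}
Let $Z(r,K)=K^{d/2}\,\|\one_{>Kr}\,G\,\one_{\leq r}\|$. There is a constant
$C$ such that
\[
\limsup_{r\to\infty}\Ex\, Z(r,K)\leq C\qquad\text{for every }K\geq1 .
\]
\end{lemm}

\begin{proof}
We may assume that $K\geq4$. Let $\chi$ be smooth on $\R^d$, equal to $1$ on
the unit ball and to $0$ outside the ball of radius $2$. Put
$\chi_r(x)=\chi(x/r)$ and $\sC=[\sT,\chi_r]$. Since
\[
\one_{>Kr}G\one_{\leq r}=\one_{>Kr}[G,\chi_r]\one_{\leq r}
=-\one_{>Kr}G\sA^*\sC\sA G\one_{\leq r},
\]
it suffices to bound $\|\one_{>Kr}G\sA^*\sC\|$. Fix $\Lambda\geq1$, and let $P$
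be the projection on the frequencies $|k|\leq\Lambda/r$.

Write $\chi_r(x)=\int_{\R^d}e^{iq\cdot x/r}\tilde\chi(q)\,dq$, with
$\tilde\chi$ a Schwartz function. For $|k|>\Lambda/r$, the bounds
\eqref{eq:mikhlin} give $|\st(k+q/r)-\st(k)|\leq C|q|/\Lambda$. Hence
\begin{equation}\label{eq:high}
\|\sC(I-P)\|\leq C/\Lambda .
\end{equation}

Next we apply Lemma \ref{lem:twoscale} to the image under $\sC P$ of each
vector of an orthonormal basis, and we sum. Since
$\sC P=\sT\chi_rP-\chi_rP\sT$, the Hilbert--Schmidt norm satisfies
\begin{equation}\label{eq:low}
\Ex\|(G\sA^*-\xi\sR)\sC P\|_{\HS}^2
\leq C\int_{|k'|\leq\Lambda/r}\int\gamma(k)\,|\hat\chi_r(k-k')|^2\,dk\,dk' .
\end{equation}
The outer domain has measure at most $C(\Lambda/r)^d$. The measures
$r^{-d}|\hat\chi_r|^2dk$ have bounded mass and concentrate at $0$. So
\eqref{eq:low} tends to zero as $r\to\infty$.

Finally, $\sC\sm=[\sR^{-1},\chi_r]$, and so
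$\one_{>Kr}\sR\sC=-\one_{>Kr}\sR\chi_r\sR^{-1}\sm^{-1}$. By \eqref{eq:R},
\begin{equation}\label{eq:hom}
\Ex\|\one_{>Kr}\,\xi\sR\sC P\|_{\HS}^2
\leq C\,\Ex|\xi|^2\,\|\one_{>Kr}\sR\chi_r\|^2_{\HS}
\leq Cr^d\sum_{|x|>Kr}|x|^{-2d}\leq CK^{-d}.
\end{equation}
The constants in \eqref{eq:high} and \eqref{eq:hom} do not depend on $K$ or
$\Lambda$. We add the three contributions and let first $r$, then $\Lambda$,
tend to infinity.
\end{proof}

\subsection{Upper bound on the Green function}

\begin{prop}\label{prop:upper}
As $r\to\infty$,
\[
\Ex\log\Big(1+\sum_{|x|\leq r}|G(x,0;z)|\Big)=o(\log r).
\]
\end{prop}

\begin{proof}
Let $g=G\delta_0$ and
\[
Q(r)=\sum_{|x|\leq r}|g(x)|+r^{d/2}\,\|\one_{>r/2}\,g\| .
\]
Fix an integer $n\geq1$ and put $r_i=2^ir$. The function $\one_{>r}g$ solves
\[
(H-z)\one_{>r}g=s,\qquad s=\one_{\leq r}H\one_{>r}g-\one_{>r}H\one_{\leq r}g .
\]
Let $s_1=\one_{\leq r_1}s$, and for $i\geq2$ let $s_i$ be the restriction of
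$s$ to $r_{i-1}<|x|\leq r_i$. We claim that
\begin{equation}\label{eq:si}
\|s_i\|\leq Cr_i^{-d/2}Q(r),\qquad i\geq1 .
\end{equation}
For $i\geq2$ this follows from $|H(x,y)|\leq C|x-y|^{-d}$. For $i=1$ we use the
same bound for the part of $g$ in $|x|\leq r/2$, and the boundedness of $H$ for
the rest.

Now $\one_{>r}g=\sum_iGs_i$. For $l\geq0$ we use the definition of $Z$ in the
terms with $i\leq l$, and $\|G\|\leq1/\eta$ in the others. With \eqref{eq:si}
this gives
\[
r_l^{d/2}\,\|\one_{>r_l}g\|\leq CQ(r)\Big(1+\sum_{1\leq i\leq l}Z(r_i,2^{l-i})\Big).
\]
By the Cauchy--Schwarz inequality,
$Q(r_n)\leq Q(r)+C\sum_{l=0}^{n-1}r_l^{d/2}\|\one_{>r_l}g\|$. Consequently
\[
1+Q(2^nr)\leq Y\,(1+Q(r)),\qquad
Y=C\Big(n+\sum_{1\leq i\leq l\leq n}Z(r_i,2^{l-i})\Big).
\]
By Lemma \ref{lem:offdiag}, $\Ex Y\leq C_1n^2$ for all $r\geq r_*(n)$, with
$C_1$ independent of $n$. By concavity of the logarithm,
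\[
\Ex\log(1+Q(2^nr))\leq\Ex\log(1+Q(r))+\log(C_1n^2),\qquad r\geq r_*(n).
\]
We iterate this inequality. Since $Q(r)\leq Cr^{d/2}$ deterministically, the
upper limit of $\Ex\log(1+Q(r))/\log r$ is at most $\log(C_1n^2)/(n\log2)$.
This tends to zero as $n\to\infty$.
\end{proof}

\subsection{Lower bound on the Green function}

At infinite frequency the Green function reduces to the bare interaction.
Together with the upper bound, this rules out screening at every positive loss.

\begin{prop}\label{prop:lower}
For all $\eta>0$ and $\kappa>0$,
\[
\lim_{L\to\infty}\ \Av_{y\in S_L}\int_{-b}^{b}
\Pb\big(|G(y,0;E+i\eta)|\leq L^{-d-\kappa}\big)\,dE=0 .
\]
\end{prop}

\begin{proof}
Let $\Gamma$ be the boundary of the rectangle $[-b-1,b+1]\times[-\eta,\eta]$,
and let $\varpi$ be the harmonic measure of its exterior, seen from infinity.
On the segment $[-b,b]+i\eta$, the density of $\varpi$ is bounded below. Put
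\[
X_y(z)=\frac{\log\big(L^d|G(y,0;z)|\big)}{\log L},
\]
and let $X_y^+$ and $X_y^-$ be its positive and negative parts.

By concavity, $\Av_{y\in S_L}X_y^+(z)$ is at most
$\log(1+C\sum_{|x|\leq2L}|G(x,0;z)|)/\log L$. By Proposition \ref{prop:upper}
and complex conjugation, its expectation tends to zero for every nonreal $z$.
Since $\|G(z)\|$ is bounded on $\Gamma$, so is $X_y^+$, and dominated
convergence gives
\begin{equation}\label{eq:Xplus}
\Av_{y\in S_L}\Ex\int_\Gamma X_y^+\,d\varpi\longrightarrow0 .
\end{equation}

For $y\neq0$ the function $z^2G(y,0;z)$ is holomorphic outside $[-b,b]$,
including at infinity, where it takes the value $-H(y,0)$. The logarithm of its
modulus is subharmonic, so
\[
\log|H(y,0)|\leq\int_\Gamma\log|G(y,0;z)|\,d\varpi(z)+C .
\]
Fix $c>0$. On the event $|H(y,0)|\geq cL^{-d}$ this reads
\[
\int_\Gamma X_y^-\,d\varpi\leq\int_\Gamma X_y^+\,d\varpi+\frac{C-\log c}{\log L}.
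\]
The inequality $|G(y,0;z)|\leq L^{-d-\kappa}$ means that $X_y^-(z)\geq\kappa$.
By \eqref{eq:Xplus} and Markov's inequality, the contribution of the event
$|H(y,0)|\geq cL^{-d}$ to the quantity in the statement tends to zero. By Lemma
\ref{lem:kernel}(iii), the contribution of its complement is as small as we
wish if $c$ is small.
\end{proof}

\section{Absence of localization}\label{sec:main}

We now pass to real frequencies. For $\epsilon\geq0$ we write
$\|\psi\|_\epsilon^2=\sum_x(1+|x|)^\epsilon|\psi(x)|^2$. Sections
\ref{sec:regular} and \ref{sec:coupling} show that the existence of an
eigenfunction forces distant particles to be coupled. Section \ref{sec:pairs}
converts this coupling into resonances.

\subsection{Regular sites}\label{sec:regular}

Suppose that $\sup_{\eta>0}\|G(E+i\eta)\delta_x\|<\infty$. By the spectral
theorem, $G(E+i\eta)\delta_x$ then converges in $\ell^2$ as $\eta\to0$ to a
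real vector, which we denote by $G(E)\delta_x$. It solves
$(H-E)G(E)\delta_x=\delta_x$, and $\|G(E+i\eta)\delta_x\|\leq\|G(E)\delta_x\|$.

For $N\geq1$, let $\mathcal D_N$ be the set of $\sigma\in\R$ such that
\begin{equation}\label{eq:DN}
\rho\big(\{v: s/2\leq|v-\sigma|\leq s\}\big)\geq s/N\qquad\text{for }0<s\leq1/N .
\end{equation}
By Lebesgue's differentiation theorem, $\mathcal D=\bigcup_N\mathcal D_N$ has
full $\rho$-measure.

We say that a site $x$ is \emph{$(N,\epsilon)$-regular} at $E\in[-b,b]$ if
$G(E)\delta_x$ exists in the above sense and
\begin{equation}\label{eq:regular}
\sum_w(1+|w-x|)^\epsilon\,G(w,x;E)^2\leq N,\qquad |G(x,x;E)|\geq\frac1N,\qquad
\sigma_x:=V_x-\frac1{G(x,x;E)}\in\mathcal D_N .
\end{equation}
The number $\sigma_x$ is the value of $V_x$ that would put the particle $x$ in
resonance at $E$. We denote by $A_x$ the random set of energies at which $x$ is
$(N,\epsilon)$-regular. It increases with $N$.

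\begin{lemm}\label{lem:regular}
Let $\epsilon\geq0$. Suppose that, with positive probability, $H$ has an
eigenfunction with $\|\psi\|_\epsilon<\infty$. Then $\Ex|A_0|>0$ for some $N$.
\end{lemm}

\begin{proof}
By translation invariance, there is $N_0$ such that, with positive probability,
$H$ has a real eigenfunction with
\begin{equation}\label{eq:psi}
\psi(0)=1,\qquad\|\psi\|_\epsilon^2\leq N_0 .
\end{equation}
This event is closed in the product topology, by weak compactness. Freeze all
the variables except $V_0$. By Fubini's theorem, with positive probability
there is a compact set $\mathcal V\subset\mathcal D$ of positive Lebesgue
measure such that \eqref{eq:psi} can be satisfied whenever $V_0\in\mathcal V$.
Let $\mathcal E\subset[-b,b]$ be the compact set of the corresponding
eigenvalues.

Let $H^0$ be the operator with $V_0=0$. If $(v,E,\psi)$ and $(v',E',\psi')$ are
two such triples, then $(H^0-E)\psi=-v\delta_0$ and
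$(H^0-E')\psi'=-v'\delta_0$. By symmetry of $H^0$,
\[
v-v'=(E-E')\langle\psi,\psi'\rangle .
\]
Thus $v$ is an $N_0$-Lipschitz function of $E\in\mathcal E$, and
$|\mathcal E|\geq|\mathcal V|/N_0>0$.

Now give $V_0$ any admissible value, and let $E\in\mathcal E$ lie outside the
countable set of eigenvalues of $H$. Then $(H-E)\psi=(V_0-v)\delta_0$ with
$V_0\neq v$, and
\[
G(E+i\eta)\delta_0=\frac{(H-E)G(E+i\eta)\psi}{V_0-v}\longrightarrow\frac{\psi}{V_0-v}
\qquad\text{in }\ell^2 .
\]
Hence $\sigma_0=v\in\mathcal D$, and the origin is $(N,\epsilon)$-regular at
$E$ for some $N$. The claim follows by monotone convergence in $N$.
\end{proof}

\subsection{Coupling of distant regular sites}\label{sec:coupling}

Fix $N$, $\epsilon$ and $\kappa>0$. For $y\in S_L$, let $\mathcal B_y(E)$ be
the event that
\[
E\in A_0\cap A_y\qquad\text{and}\qquad|G(y,0;E)|\geq L^{-d-\kappa},
\]
and put
\[
\pi_L=\Av_{y\in S_L}\int_{-b}^b\Pb(\mathcal B_y(E))\,dE .
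\]

\begin{prop}\label{prop:coupling}
If $\Ex|A_0|>0$, then $\liminf_{L\to\infty}\pi_L>0$ for every $\kappa>0$.
\end{prop}

\begin{proof}
Let $h_z$ be the harmonic measure of the upper half-plane at $z$, that is, the
Poisson kernel on $\R$. Choose $\theta>0$ such that
$(1-3\theta)(d+\kappa)>d+\kappa/2$, and set
\[
A_x^\eta=\{E\in A_x:\ h_{E+i\eta}(A_x)\geq1-\theta\}.
\]
For almost every $E\in A_0$ we have $h_{E+i\eta}(A_0)\to1$ as $\eta\to0$. We
can therefore fix $\eta>0$ with $\Ex|A_0^\eta|>0$. Since the shifts are mixing,
\begin{equation}\label{eq:mixing}
\lim_{|y|\to\infty}\Ex|A_0^\eta\cap A_y^\eta|=\int_{-b}^b\Pb(E\in A_0^\eta)^2\,dE>0 .
\end{equation}

The function $f(z)=G(y,0;z)$ is a linear combination of two Herglotz functions,
each of modulus at most $1/\im z$. By the theorems of Kolmogorov and Smirnov,
after a conformal map to the disk it belongs to $H^{1/2}$, with a bound on its
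norm; see \cite[Chapters 2--4]{Dur}. For $\im z=\eta$ we thus have
\begin{equation}\label{eq:smirnov}
\log|f(z)|\leq\int\log|f(E'+i0)|\,dh_z(E'),\qquad
\int\log^+|f(E'+i0)|\,dh_z(E')\leq C_\eta .
\end{equation}

Suppose that $\pi_L\to0$ along a sequence. Let $B_y$ be the set of energies $E$
at which $\mathcal B_y(E)$ occurs. Then
$\Av_{y\in S_L}\Pb(|B_y|>\pi\eta\theta)\to0$ along that sequence. If
$|B_y|\leq\pi\eta\theta$ and $E\in A_0^\eta\cap A_y^\eta$, then
\[
h_{E+i\eta}\big((A_0\cap A_y)\setminus B_y\big)\geq1-3\theta .
\]
On the set $(A_0\cap A_y)\setminus B_y$ we have $|f|<L^{-d-\kappa}$. So
\eqref{eq:smirnov} gives, for large $L$,
\[
\log|G(y,0;E+i\eta)|\leq-(1-3\theta)(d+\kappa)\log L+C_\eta
\leq-(d+\kappa/2)\log L .
\]
By \eqref{eq:mixing}, this happens on a set of configurations, energies and
sites $y\in S_L$ whose normalized measure stays bounded away from zero. That
contradicts Proposition \ref{prop:lower}.
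\end{proof}

\subsection{Resonant pairs}\label{sec:pairs}

In the next two lemmas, constants may depend on $N$ and $\epsilon$, but not on
$E$, $y$ or $L$. A prime marks the Green function after some of the $V_x$ have
been changed. We first bring a single distant particle close to resonance.

\begin{lemm}\label{lem:one}
If $\epsilon>0$, then $\pi_L\leq CL^{\kappa-\epsilon/2}$.
\end{lemm}

\begin{proof}
Fix $E$ and omit it from the notation. Consider a configuration in
$\mathcal B_y$, and put $q=G(y,0)/G(y,y)$. By \eqref{eq:regular},
\[
N^{-1/2}L^{-d-\kappa}\leq|q|\leq N^{3/2}L^{-\epsilon/2}.
\]
Replace $V_y$ by $v\neq\sigma_y$. We apply the rank-one resolvent formula at
$E+i\eta$ and let $\eta\to0$. This shows that $G'\delta_0$ exists, and that
\[
G'(y,0)=\frac{q}{v-\sigma_y},\qquad
G'\delta_0=G\delta_0+\frac{G'(y,0)-G(y,0)}{G(y,y)}\,G\delta_y .
\]
Let $s=N^{-5/2}L^{\epsilon/2}|q|$, so that $s\leq1/N$, and take
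$s/2\leq|v-\sigma_y|\leq s$. Then
\[
L^{-\epsilon/2}\leq|G'(y,0)|\leq2N^{5/2}L^{-\epsilon/2}.
\]
Since $\|G\delta_y\|_\epsilon^2\leq N(1+2L)^\epsilon$, it follows that
$\|G'\delta_0\|_\epsilon^2\leq N_1$, where $N_1$ depends only on $N$ and
$\epsilon$. The new configuration thus belongs to the event
\[
\mathcal C_y=\big\{G\delta_0\text{ exists},\ \|G\delta_0\|_\epsilon^2\leq N_1,\
|G(y,0)|\geq L^{-\epsilon/2}\big\}.
\]
By \eqref{eq:DN}, these values of $v$ have $\rho$-measure at least
$s/N\geq cL^{-d-\kappa+\epsilon/2}$. Fubini's theorem in $V_y$ therefore gives
\[
\Pb(\mathcal C_y)\geq cL^{-d-\kappa+\epsilon/2}\,\Pb(\mathcal B_y).
\]
On the other hand, at most $N_1$ of the events $\mathcal C_y$, $y\in S_L$, can
occur together, because each of them contributes at least $1$ to
$\|G\delta_0\|_\epsilon^2$. Hence
$\sum_{y\in S_L}\Pb(\mathcal B_y)\leq CL^{d+\kappa-\epsilon/2}$.
\end{proof}

Next we bring both particles of a pair close to resonance.

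\begin{lemm}\label{lem:two}
Let $\epsilon=0$ and $p>0$. There are positive constants $c_1$, $c$, $C$ such
that, for large $L$,
\[
\mathcal I_p\big(c_1L^{-d-\kappa}\big)\geq cL^{p-\kappa}\big(\pi_L-CL^{1-d}\big).
\]
\end{lemm}

\begin{proof}
Fix $E$, and let $\mathcal B_y'$ be the part of $\mathcal B_y(E)$ on which
$g=|G(y,0;E)|\leq L^{-1/2}$. If the origin is regular, at most $NL$ sites $y$
violate this inequality. So passing from $\mathcal B_y$ to $\mathcal B'_y$
lowers $\pi_L$ by at most $CL^{1-d}$.

Consider a configuration in $\mathcal B'_y$. Let $\mathsf g(z)$ be the
$2\times2$ block of $G(z)$ on the sites $0$ and $y$. For large $L$, the matrix
$\mathsf g(E)$ has a bounded inverse, by \eqref{eq:regular}. The diagonal
entries of $\mathsf g(E)^{-1}$ are $V_x-\sigma_x+O(g^2)$ for $x=0,y$. Its
off-diagonal entries have modulus between $cg$ and $Cg$. The resolvent identity
gives $\|\mathsf g(E+i\eta)-\mathsf g(E)\|\leq2N\eta$.

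Take $\eta=c_1L^{-d-\kappa}\leq c_1g$ with $c_1$ small, and $z=E+i\eta$. Then
$\mathsf g(z)^{-1}$ has diagonal entries $V_x-\sigma_x+O(g)$, and its
off-diagonal entries are still of the exact order $g$. Replace $(V_0,V_y)$ by
$(v,v')$ with $|v-\sigma_0|\leq g$ and $|v'-\sigma_y|\leq g$. The new block
satisfies
\[
\mathsf g'(z)^{-1}=\mathsf g(z)^{-1}+\operatorname{diag}(v-V_0,\,v'-V_y).
\]
All entries of this matrix are $O(g)$, so its determinant is $O(g^2)$, and
$|G'(y,0;z)|\geq c/g$. By \eqref{eq:DN}, these pairs $(v,v')$ have probability
at least $g^2/N^2$. Fubini's theorem in $(V_0,V_y)$ gives
\[
\Ex|G(y,0;z)|^2\geq c\,\Pb(\mathcal B_y').
\]
We insert this in \eqref{eq:Ip}, keeping only $y\in S_L$ and $|E|\leq b$.
\end{proof}

\subsection{Slow spreading and point spectrum}

We shall use Minami's inequality \cite{Min}; see also \cite{GV}. It states
that, if $\mathsf M$ is a $2\times2$ matrix with positive definite imaginary
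part, then
\[
\int_{\R^2}\det\im\big(\operatorname{diag}(v,v')-\mathsf M\big)^{-1}\,dv\,dv'\leq\pi^2 .
\]
Every $2\times2$ principal block of $G(z)$ has this form, with $\mathsf M$
independent of the two values of $V$ concerned. So if $\rho$ has a bounded
density, the expected determinant of every $2\times2$ principal block of
$\im G(z)$ is bounded, uniformly in $z$.

\begin{lemm}\label{lem:slow}
Assume that $\rho$ has a bounded density. Let $0<p\leq1$ and $0<\beta<1/d$, and
suppose that $\mathcal I_p(\eta)\leq\eta^{-\beta p}$ for all small $\eta$. Then
the spectral measure $\mu$ of $\delta_0$ is almost surely purely atomic.
\end{lemm}

\begin{proof}
Let $I_-=(E-\eta,E]$, $I_+=(E,E+\eta]$ and $I=I_-\cup I_+$. We first prove
that, for some $c>0$,
\begin{equation}\label{eq:split}
\frac1\eta\,\Ex\int_\R\min\big(\mu(I_-),\mu(I_+)\big)\,dE\leq C\eta^{c}.
\end{equation}
Put $L=\eta^{-\beta'}$ with $\beta<\beta'<1/d$. Let $P_I$ denote the spectral
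projections of $H$, and set $e_\pm=\|\one_{>L}P_{I_\pm}\delta_0\|^2$. By
Plancherel's theorem, and since $m_p$ is even,
\[
\frac1\eta\,\Ex\int e_\pm\,dE\leq\frac{C}{\eta L^p}\int_0^\infty\min(\eta^2,t^{-2})\,m_p(t)\,dt .
\]
The hypothesis and \eqref{eq:abel} give $\int_0^Tm_p\leq CT^{1+\beta p}$ for
large $T$. As $\beta p<1$, a dyadic decomposition yields
\begin{equation}\label{eq:tail}
\frac1\eta\,\Ex\int e_\pm\,dE\leq CL^{-p}\eta^{-\beta p}=C\eta^{(\beta'-\beta)p}.
\end{equation}

Let $\mathcal A_x$ be the event that $P_I\one_{\{|\cdot-x|\leq L\}}P_I$ has at
least two eigenvalues in $[1/2,1]$, counted with multiplicity. Suppose that
$e_\pm<\mu(I_\pm)/4$ for both signs. Then every unit vector in the span of the
two orthogonal vectors $P_{I_\pm}\delta_0$ has at least half of its mass in
$|x|\leq L$, so $\mathcal A_0$ occurs. In all cases, therefore,
\begin{equation}\label{eq:cases}
\min\big(\mu(I_-),\mu(I_+)\big)\leq4(e_-+e_+)+\mu(I)\one_{\mathcal A_0}.
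\end{equation}

Let $\lambda_1\geq\lambda_2\geq\dots$ be the eigenvalues of
$X=\one_{\leq2L}P_I\one_{\leq2L}$, and put
$s_2(X)=\sum_{i<j}\lambda_i\lambda_j$. Then $2s_2(X)\geq\lambda_2\tr X$. If
$\mathcal A_x$ occurs for some $|x|\leq L$, then $\lambda_2\geq1/2$. By
translation invariance,
\[
\Ex\big[\mu(I)\one_{\mathcal A_0}\big]
=\Av_{|x|\leq L}\Ex\big[P_I(x,x)\one_{\mathcal A_x}\big]\leq CL^{-d}\,\Ex\,s_2(X).
\]
The quantity $s_2$ is monotone on nonnegative matrices and equals the sum of
the $2\times2$ principal minors. Since $P_I\leq2\eta\im G(E+i\eta)$, Minami's
inequality gives $\Ex\,s_2(X)\leq C\eta^2L^{2d}$. Only $|E|\leq b+\eta$
contributes to \eqref{eq:split}. Hence the last term in \eqref{eq:cases}
contributes at most $C\eta L^d=C\eta^{1-\beta'd}$. With \eqref{eq:tail}, this
proves \eqref{eq:split}.

Now translate the dyadic grid by $\vartheta\in[0,1)$. Let $\Sigma_j(\vartheta)$
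be the sum, over the intervals of length $2^{-j}$, of the $\mu$-mass of the
lighter half, with ties broken to the left. By \eqref{eq:split},
$\Ex\int_0^1\Sigma_j\,d\vartheta\leq C2^{-cj}$. So almost surely there is a
$\vartheta$ with $\sum_j\Sigma_j(\vartheta)<\infty$. The points that lie in a
lighter half at some level $j\geq j_0$ have total mass at most
$\sum_{j\geq j_0}\Sigma_j(\vartheta)$. Each interval of level $j_0$ contains at
most one other point. Letting $j_0\to\infty$, we see that $\mu$ is carried by a
countable set.
\end{proof}

\subsection{Delocalization}

We can now state and prove the main results. Both hold under the assumptions of
section \ref{sec:model}, in every dimension $d\geq2$ and at every strength of
the disorder.

\begin{theo}\label{thm:eig}
Almost surely, the operator $H$ in \eqref{eq:H} has the following two
properties.
\begin{itemize}
\item[{\rm (i)}] There is no eigenfunction $\psi\in\ell^2(\Z^d)$ such that
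$\sum_x|x|^\epsilon|\psi(x)|^2<\infty$ for some $\epsilon>0$.
\item[{\rm (ii)}] For every nonzero $\psi\in\ell^2(\Z^d)$ and every $p>0$,
\[
\sup_{t\geq0}\ \sum_x|x|^p\,|(e^{-itH}\psi)(x)|^2=\infty .
\]
\end{itemize}
\end{theo}

\begin{proof}
It suffices to prove (i) for each rational $\epsilon>0$. If it fails with
positive probability, Lemma \ref{lem:regular} provides $N$ with $\Ex|A_0|>0$.
Take $\kappa=\epsilon/4$. Proposition \ref{prop:coupling} gives
$\liminf\pi_L>0$, whereas Lemma \ref{lem:one} gives
$\pi_L\leq CL^{-\epsilon/4}$. This is a contradiction.

Suppose that the supremum in (ii) is finite. By the RAGE theorem, $\psi$ has no
component in the continuous subspace, so $P_{\{E\}}\psi\neq0$ for some $E$.
This eigenfunction is the limit of $T^{-1}\int_0^Te^{itE}e^{-itH}\psi\,dt$ as
$T\to\infty$. By convexity and Fatou's lemma it has a finite $p$-th moment,
which (i) excludes.
\end{proof}

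\begin{theo}\label{thm:transport}
Assume in addition that $\rho$ has a bounded density. Then, for every $p>0$,
the moments \eqref{eq:Ip} of the absorbed energy satisfy
\[
\limsup_{\eta\to0}\ \frac{\log\mathcal I_p(\eta)}{\log(1/\eta)}\ \geq\ \frac pd .
\]
\end{theo}

\begin{proof}
Since $\mathcal I_p^{1/p}$ is nondecreasing in $p$, we may assume that
$p\leq1$. If the claim fails, there is $\beta\in(0,1/d)$ such that
$\mathcal I_p(\eta)\leq\eta^{-\beta p}$ for all small $\eta$. By Lemma
\ref{lem:slow}, $H$ almost surely has an eigenvalue. Lemma \ref{lem:regular}
with $\epsilon=0$ and Proposition \ref{prop:coupling} then give
$\liminf\pi_L>0$ for every $\kappa>0$. By Lemma \ref{lem:two},
\[
cL^{p-\kappa}\leq\mathcal I_p\big(c_1L^{-d-\kappa}\big)\leq CL^{(d+\kappa)\beta p}
\]
for all large $L$. As $d\beta<1$, this is impossible when $\kappa$ is small.
\end{proof}

Two remarks complete these statements. First, Theorem \ref{thm:eig} says much
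more than that modes inherit a dipolar tail. A tail of size $|x|^{-d}$ would
leave all moments of order less than $d$ finite. The divergence of every moment
comes from resonances with particles at arbitrarily large distances. Second,
the decay $|x|^{-d}$ is the exact threshold for both theorems. If it is
replaced by $|x|^{-d-\alpha}$ with any $\alpha>0$, strong disorder produces
power-law localization \cite{AM}.

\section{Concluding remarks}\label{sec:end}

We have shown that disorder does not confine the plasmon resonances of a
space-filling array of dipole-coupled nanoparticles. No mode has a finite
localization radius, in the sense of any moment. As the loss $\eta$ decreases,
the absorbed energy spreads at least as far as $\eta^{-1/d+o(1)}$, in the sense
of moments and along a sequence of losses. The particular form of the kernel
\eqref{eq:T} entered only through Lemma \ref{lem:kernel} and the fact that it
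is real and symmetric.

Two questions remain open. The first is whether the spectrum of $H$ is purely
continuous. Proposition \ref{prop:coupling} determines the coupling between
distant particles up to a factor $L^{o(1)}$, and this is too coarse to detect
the logarithmic divergence in Levitov's count. The second is the corresponding
problem for the full Neumann--Poincar\'e operator of a random suspension. There
each particle carries infinitely many modes, and the rank-one arguments of
section \ref{sec:main} would have to be replaced.

\appendix
\section{The dipole kernel}\label{app}

We prove Lemma \ref{lem:kernel}. Let $\Phi$ be the fundamental solution of the
Laplacian, so that $\sT=\omega_d\nabla^2\Phi$ away from the origin. Let $\chi$
be a smooth function that vanishes near $0$ and equals $1$ for $|x|\geq1/2$.
The function $\mathsf K=\omega_d\nabla^2(\chi\Phi)$ is smooth, belongs to
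$L^2(\R^d)$, and coincides with $\sT$ on $\Z^d$. Moreover,
$\varphi=\Delta(\chi\Phi)$ is smooth and compactly supported. The Fourier
transform of $\mathsf K$ on $\R^d$ is therefore
\[
\hat{\mathsf K}(q)=\omega_d\,\frac{qq^T}{|q|^2}\,\hat\varphi(q),
\]
where $\hat\varphi$ is a Schwartz function. Periodizing the inversion formula
gives $\st(k)=\sum_{n\in\Z^d}\hat{\mathsf K}(k+2\pi n)$, and \eqref{eq:mikhlin}
follows. The symbol is Hermitian because $\sT(x)$ is real, symmetric and even
in $x$. This proves (i).

For (ii), cut the symbol into smooth pieces supported where $|k|$ is of order
$2^{-j}$, $j\geq0$. Integration by parts bounds the kernel of the $j$-th piece
by $C2^{-jd}\min\{1,(2^{-j}|x|)^{-d-1}\}$. The sum over $j$ is $O(|x|^{-d})$.

For (iii), we have $H(y,0)=|y|^{-d}f(a_y,a_0,y/|y|)$, where
\[
f(a,a',e)=a\cdot a'-d\,(a\cdot e)(a'\cdot e).
\]
Let $a$ and $a'$ be nonzero, and suppose that $f(a,a',\cdot)$ vanishes on the
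whole unit sphere. Taking $e\perp a$ gives $a\cdot a'=0$. Then the product of
two nonzero linear forms vanishes identically, which is absurd. So
$f(a,a',\cdot)$ is a nonzero polynomial on the sphere, and its zero set has
measure zero. The directions of the points of $S_L$ equidistribute as
$L\to\infty$. Hence the upper limit in (iii) is at most
$\Pb(|f(a,a',e)|\leq2^dc)$, where $a$ and $a'$ are independent copies of $a_0$
and $e$ is independent of them and uniform on the sphere. This probability
tends to zero with $c$. \qed

\begin{thebibliography}{99}

\bibitem{AM} M. Aizenman and S. Molchanov, Localization at large disorder and
at extreme energies: an elementary derivation, Comm. Math. Phys., 157 (1993),
245--278.

\bibitem{AW1} M. Aizenman and S. Warzel, Resonant delocalization for random
Schr\"odinger operators on tree graphs, J. Eur. Math. Soc., 15 (2013),
1167--1222.

\bibitem{AW2} M. Aizenman and S. Warzel, Boosted Simon--Wolff spectral
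criterion and resonant delocalization, Comm. Pure Appl. Math., 69 (2016),
2195--2218.

\bibitem{ADM} H. Ammari, Y. Deng, and P. Millien, Surface plasmon resonance of
nanoparticles and applications in imaging, Arch. Ration. Mech. Anal., 220
(2016), 109--153.

\bibitem{And} P. W. Anderson, Absence of diffusion in certain random lattices,
Phys. Rev., 109 (1958), 1492--1505.

\bibitem{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of
homogenization, Comm. Pure Appl. Math., 40 (1987), 803--847.

\bibitem{DKSS} X. Deng, V. E. Kravtsov, G. V. Shlyapnikov, and L. Santos,
Duality in power-law localization in disordered one-dimensional systems, Phys.
Rev. Lett., 120 (2018), 110602.

\bibitem{Dur} P. L. Duren, \emph{Theory of $H^p$ Spaces}, Academic Press, New
York, 1970.

\bibitem{GK} F. Germinet and A. Klein, A characterization of the Anderson
metal-insulator transport transition, Duke Math. J., 124 (2004), 309--350.

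\bibitem{GKS} F. Germinet, A. Klein, and J. H. Schenker, Dynamical
delocalization in random Landau Hamiltonians, Ann. of Math., 166 (2007),
215--244.

\bibitem{GNO} A. Gloria, S. Neukamm, and F. Otto, A regularity theory for
random elliptic operators, Milan J. Math., 88 (2020), 99--170.

\bibitem{GV} G. M. Graf and A. Vaghi, A remark on the estimate of a determinant
by Minami, Lett. Math. Phys., 79 (2007), 17--22.

\bibitem{Her} M. R. Herman, Une m\'ethode pour minorer les exposants de
Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme
d'Arnold et de Moser sur le tore de dimension 2, Comment. Math. Helv., 58
(1983), 453--502.

\bibitem{Lev1} L. S. Levitov, Absence of localization of vibrational modes due
to dipole-dipole interaction, Europhys. Lett., 9 (1989), 83--86.

\bibitem{Lev2} L. S. Levitov, Delocalization of vibrational modes caused by
electric dipole interaction, Phys. Rev. Lett., 64 (1990), 547--550.

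\bibitem{Min} N. Minami, Local fluctuation of the spectrum of a
multidimensional Anderson tight binding model, Comm. Math. Phys., 177 (1996),
709--725.

\bibitem{MCG} N. B. Murphy, E. Cherkaev, and K. M. Golden, Anderson transition
for classical transport in composite materials, Phys. Rev. Lett., 118 (2017),
036401.

\bibitem{PV} G. C. Papanicolaou and S. R. S. Varadhan, Boundary value problems
with rapidly oscillating random coefficients, in \emph{Random Fields}, Colloq.
Math. Soc. J\'anos Bolyai 27, North-Holland, Amsterdam, 1981, 835--873.

\bibitem{SSS} A. K. Sarychev, V. A. Shubin, and V. M. Shalaev, Anderson
localization of surface plasmons and nonlinear optics of metal-dielectric
composites, Phys. Rev. B, 60 (1999), 16389--16408.

\bibitem{Shi} Y. Shi, A multi-scale analysis proof of the power-law
localization for random operators on $\Z^d$, J. Differential Equations, 297
(2021), 201--225.

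\bibitem{SW} B. Simon and T. Wolff, Singular continuous spectrum under rank one
perturbations and localization for random Hamiltonians, Comm. Pure Appl. Math.,
39 (1986), 75--90.

\bibitem{SS} E. Sorets and T. Spencer, Positive Lyapunov exponents for
Schr\"odinger operators with quasi-periodic potentials, Comm. Math. Phys., 142
(1991), 543--566.

\bibitem{SFB} M. I. Stockman, S. V. Faleev, and D. J. Bergman, Localization
versus delocalization of surface plasmons in nanosystems: can one state have
both characteristics?, Phys. Rev. Lett., 87 (2001), 167401.

\end{thebibliography}

\end{document}
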